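\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\bf Quasi-polynomial bounds for graph decompositions\\[3pt] and optimal error-correcting cooling codes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip12pt

\noindent{\bf Abstract:}
Wilson's theorem states that $K_n$ decomposes into copies of a given graph $H$ whenever the obvious divisibility conditions hold and $n$ is large enough. It underlies many constructions of optimal codes, including error-correcting cooling codes. For a general graph on $k$ vertices, the earlier proofs need $n$ to be at least exponential in $k$, even to produce a single decomposition. This paper proves that $n\ge k^{O(\log^2k)}$ suffices for every graph $H$. The bound improves to $k^{O(\log k)}$ for almost all graphs and to $k^{O(d)}$ for $d$-degenerate graphs. The theorem extends to nearly complete host graphs and to exact packing numbers. The proof turns the problem into one of tiling the directions of a finite plane, which is solved using set systems with small intersections. As an application, we obtain explicit lengths from which the optimal sizes of $(n,t,w,w-2)$ constant-power and low-power error-correcting cooling codes are attained.

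\section{Introduction}

Cooling codes, due to Chee et al.~\cite{cekv,cekvw}, protect an on-chip bus with $n$ wires from overheating. A transmission must leave the $t$ hottest wires unchanged and must survive $e$ errors. If it switches at most $w$ wires, one speaks of a low-power error-correcting cooling (LPECC) code. If it switches exactly $w$ wires, one speaks of a constant-power error-correcting cooling (CPECC) code.

Optimal codes of both kinds were found by Zhao and Zhang \cite{zz} and by Liu, Tong, Zhang, Zhao and Zhao \cite{ltz}; see \cite{lzy,th} for later work. For $e=w-2$, these codes come from packings of $K_n$ with copies of a graph $H$ that grows with $t$ and $w$. Their lengths are either unspecified or enormous, because they are inherited from the existence theorems of design theory. This leads to a basic question about those theorems.

Wilson \cite{w76} proved that, for every graph $H$, the edges of $K_n$ can be partitioned into copies of $H$ provided that
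\begin{itemize}
\item[(1)] the number of edges of $H$ divides $\binom n2$;
\item[(2)] the greatest common divisor of the degrees of $H$ divides $n-1$;
\item[(3)] $n\ge n_0(H)$.
\end{itemize}
\emph{How large must $n_0(H)$ be when $H$ has $k$ vertices?}

Wilson's theorem has been extended to dense host graphs \cite{gus,bklo,gklmo}, to optimal packings \cite{cy} and to hypergraphs \cite{gklo}, always with $H$ fixed and $n$ large. For $H=K_k$, Chang \cite{chang} gave the bound $e^{k^{k^2}}$. Keevash \cite{kee} obtained $k^{O(k^7)}$ and remarked that his argument also applies to other graphs. For trees, Yuster \cite{yus} proved a polynomial bound, and Montgomery, Pokrovskiy and Sudakov \cite{mps} showed that every large tree on $k$ vertices decomposes $K_{2k-1}$. Buratti and Pasotti \cite{bp} used character sums to improve Wilson's construction \cite{w72} for prime power orders.

For a general graph, we know of no earlier result giving even one decomposable $K_n$ of subexponential order. There is a reason for this. A random graph of density $1/2$ on $n$ vertices contains at most $n^k2^{-e(H)}$ copies of $H$ on average. So a method whose uncovered edges look random cannot be expected to get halfway unless $n\ge 2^{e(H)/k}$. Algebraic constructions avoid this barrier for special graphs, but a typical $H$ has no structure to exploit.

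We pass the barrier for all graphs. If $H$ has $k$ vertices, $e(H)$ edges and degeneracy $d$, put
\[
\theta(H)=\min\Big\{\log^2k,\ \ \frac{k^2\log k}{e(H)},\ \ d\Big\}.
\]
Our main result, Theorem~\ref{thm:main}, implies that
\[
n_0(H)\le k^{c\,\theta(H)}\le 2^{c\log^3k}
\]
for an absolute constant $c$. In particular, $n_0(H)$ is polynomial in $k$ for planar graphs and for graphs of bounded degree. Table~I compares this with earlier bounds.

\begin{table}[!htbp]
\begin{center}
{\footnotesize TABLE I: UPPER BOUNDS ON $n_0(H)$ FOR A GRAPH $H$ WITH $k$ VERTICES}

\vspace{0.3cm}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}
\hline Bound & Constraints & Reference\\ \hline
finite & None & \cite{w76}\\ \hline
$e^{k^{k^2}}$ & $H=K_k$ & \cite{chang}\\ \hline
$k^{O(k^7)}$ & stated for $H=K_k$ & \cite{kee}\\ \hline
$k^{O(1)}$ & $H$ is a tree & \cite{yus}\\ \hline
$k^{O(\log^2k)}$ & None & Theorem \ref{thm:main}\\ \hline
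$k^{O(\log k)}$ & $e(H)\ge k^2/5$ (almost all graphs) & Theorem \ref{thm:main}\\ \hline
$k^{O(d)}$ & $H$ is $d$-degenerate & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\end{center}
\end{table}

The paper is arranged as follows. Section 2 gives definitions, quoted results and a greedy embedding lemma. Section 3 contains the main new idea. We reduce the decomposition of a complete graph on a finite plane to a tiling of its set of slopes (see Lemma~\ref{lem:slopes}). We then show that an arbitrary subset of $\F_3^m$ nearly tiles a space whose dimension is polynomial in $m$ (see Lemma~\ref{lem:nw} and Theorem~\ref{thm:one}). The set systems used there are borrowed from the theory of pseudorandomness \cite{nw,rrv}. In Section 4, we pass from one complete graph to all nearly complete divisible graphs (see Theorem~\ref{thm:main} and Corollary~\ref{cor:packing}). That section adapts the absorbers of \cite{bklo} and the switchers of \cite{gklmo}, and places them inside blow-ups. Section 5 treats cooling codes (see Theorem~\ref{thm:codes}), and Section 6 lists open problems.

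\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Logarithms are to base $2$, and all constants implied by $O(\cdot)$ are absolute. Graphs are finite and simple. For a graph $G$, we write $v(G)$, $e(G)$ and $\delta(G)$ for its order, size and minimum degree, $d_G(x)$ for the degree of $x$, and $\gcd(G)$ for the greatest common divisor of its degrees. An edge-disjoint union is written $G+G'$, and $G-G'$ is obtained by deleting the edges of $G'$. The {\em degeneracy} of $G$ is the least $d$ for which the vertices can be ordered so that each has at most $d$ earlier neighbours.

\begin{definition}
A graph $G$ is {\em $H$-decomposable} if its edges can be partitioned into copies of $H$. It is {\em $H$-divisible} if $e(H)\mid e(G)$ and $\gcd(H)\mid d_G(x)$ for every vertex $x$. It is {\em $\gamma$-dense} if $\delta(G)\ge(1-\gamma)v(G)$.
\end{definition}

Every $H$-decomposable graph is $H$-divisible. In a $\gamma$-dense graph on $n$ vertices, each vertex has at most $\gamma n$ non-neighbours, counting itself; in particular, $\gamma n\ge1$. The largest number of edge-disjoint copies of $H$ in $G$ is denoted by $P(H,G)$.

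\begin{definition}
An {\em $(n,t,w,e)$-LPECC code} of size $M$ consists of families $\mathcal P_1,\dots,\mathcal P_M$ of subsets of $[n]$ with the following properties:
\begin{itemize}
\item[$\mathbf A(t)$:] each $t$-subset of $[n]$ is disjoint from some member of each $\mathcal P_i$;
\item[$\mathbf B(w)$:] all members have at most $w$ elements;
\item[$\mathbf C(e)$:] members of different families have symmetric difference of size at least $2e+1$.
\end{itemize}
It is a {\em CPECC code} if all members have exactly $w$ elements. The largest possible sizes are denoted by $C(n,t,w,e)$ and $C'(n,t,w,e)$, respectively.
\end{definition}

The {\em blow-up} $G[g]$ has vertex set $V(G)\times[g]$, with $(x,i)$ adjacent to $(y,j)$ when $xy\in E(G)$. The sets $\{x\}\times[g]$ are its {\em classes}. A $K_k$-decomposition of $K_k[g]$ is a transversal design. Chowla, Erd\H os and Straus proved that the number of mutually orthogonal Latin squares of order $g$ grows at least as a fixed power of $g$, which can be stated as follows.

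\begin{theorem}[\cite{ces}]\label{thm:td}
There is a positive integer $c_0$ such that $K_k[g]$ is $K_k$-decomposable whenever $k\ge2$ and $g\ge k^{c_0}$.
\end{theorem}

It follows that $F[g]$ is $F$-decomposable for any graph $F$ with $g\ge v(F)^{c_0}$. By permuting each class, we may make the decomposition contain any one prescribed copy of $F$ of the form $x\mapsto(x,i_x)$.

\begin{theorem}[\cite{hs}]\label{thm:hs}
If $G$ is $(1/r)$-dense and $r\mid v(G)$, then $V(G)$ can be partitioned into cliques of order $r$.
\end{theorem}

The next result is the standard consequence of Weil's bound on character sums.

\begin{theorem}[see \cite{bgw}]\label{thm:weil}
Let $q$ be a prime power and let $N\ge2$ divide $q-1$. Let $b_1,\dots,b_i\in\F_q$ be distinct, and let $C_1,\dots,C_i$ be cosets of the subgroup of index $N$ in $\F_q^*$. Then at least $q/N^i-i\sqrt q$ elements $x\in\F_q$ satisfy $x+b_l\in C_l$ for all $l\in[i]$.
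\end{theorem}

Our last tool embeds a sparse graph into a dense one. The members of a $K_u$-decomposition are called {\em blocks}. When $u=2$, the blocks are just the edges.

\begin{lemma}\label{lem:greedy}
Let $u,\Delta\ge2$ and $\gamma\le(4\Delta u)^{-4}$. Let $G$ be a $\gamma$-dense graph on $n$ vertices with a given $K_u$-decomposition. Let $A$ be a graph with at most $\gamma n^2$ vertices and maximum degree at most $\Delta$, and let $R$ be an independent set of $A$, whose elements are called roots. Suppose that $\phi:R\to V(G)$ takes each value at most $\gamma n$ times, and takes different values on roots with a common neighbour.

Then $\phi$ extends to $V(A)$ so that the edges of $A$ are mapped to edges of $G$ in pairwise distinct blocks, and each vertex of $G$ lies in at most $5\Delta\sqrt\gamma\,n$ of these blocks.
\end{lemma}

\begin{proof}
Put $\eta=\sqrt\gamma$, so that $\eta n\ge1$. We place the other vertices of $A$ one at a time, always giving different images to vertices with a common neighbour. Suppose that $z$ is being placed, and that its neighbours placed earlier are $y_1,\dots,y_i$. The blocks $B_l\supseteq\{\phi(y_l),\phi(z)\}$ become {\em used}, and the {\em trace} of $z$ is
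\[
\{\phi(z)\}\cup\bigcup_{l\in[i]}\big(B_l\setminus\{\phi(y_l)\}\big).
\]
It has at most $\Delta u$ elements. Call a vertex {\em full} if it lies in at least $\eta n$ traces. We require each new trace to avoid the full vertices.

Under this rule, every vertex $x$ lies in at most $2\eta n$ traces, and so has at most $3\eta n$ preimages. At most $3\Delta\eta n$ used blocks come from an edge of $A$ with an end mapped to $x$. Any other used block through $x$ is the block through $x$ and $\phi(z)$ for some $z$ whose trace contains $x$. Thus $x$ lies in at most $5\Delta\eta n$ used blocks. Also, at most $\Delta u\gamma n^2/(\eta n)=\Delta u\eta n$ vertices are full.

All the requirements are met if $\phi(z)$ avoids the following vertices:
\begin{itemize}
\item[(1)] the full vertices, the non-neighbours of each $\phi(y_l)$, and the images of vertices that share a neighbour with $z$;
\item[(2)] for each $l$, the vertices of every block $B\ni\phi(y_l)$ such that $B$ is used, or $B\setminus\{\phi(y_l)\}$ contains a full vertex or some $\phi(y_{l'})$.
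\end{itemize}
Their number is at most
\[
\Delta u\eta n+\Delta\gamma n+\Delta^2+\Delta u(5\Delta\eta n+\Delta u\eta n+\Delta)\le10\Delta^2u^2\eta n<n.
\]
So a suitable image always exists.
\end{proof}

\begin{corollary}\label{cor:cover}
Let $F$ be a graph with $f\ge3$ vertices and at least one edge, and let $f\gamma\le(4fu)^{-4}$. Let $G$ be a $\gamma$-dense graph on $n$ vertices with a $K_u$-decomposition, and let $L$ be a subgraph of the complement of $G$. Then each edge of $L$ can be completed to a copy of $F$ by edges of $G$, so that all the added edges lie in distinct blocks and each vertex lies in at most $5f\sqrt{f\gamma}\,n$ of these blocks.
\end{corollary}

\begin{proof}
For each edge $xy$ of $L$, take a separate copy of $K_f$ with one edge deleted, and map the ends of the deleted edge to $x$ and $y$. Apply Lemma~\ref{lem:greedy} with $f\gamma$ in place of $\gamma$. In each resulting $K_f$, keep a copy of $F$ that contains $xy$.
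\end{proof}

\section{Decompositions of one complete graph}

Throughout Sections 3 and 4, $H$ is a graph with $k\ge3$ vertices, none of them isolated, and $\theta=\theta(H)$. Note that $\theta\ge1$. In this section, we decompose one complete graph into copies of $H$ and of two auxiliary graphs that differ by a single edge.

\subsection{Tiles and slopes}

\begin{definition}
Let $J$ be a graph and $\Gamma$ a vector space over $\F_3$. A set $S\subseteq\Gamma$ is a {\em $J$-tile} if there is an injective labelling $\ell:V(J)\to\Gamma$ such that $ab\mapsto\ell(a)+\ell(b)$ is a bijection from $E(J)$ to $S$. We call $\ell(a)+\ell(b)$ the {\em sum} of the edge $ab$.
\end{definition}

The image of a $J$-tile under an injective affine map $x\mapsto Lx+v$ is again a $J$-tile, with labelling $L\ell+v/2$. This freedom is the reason for using sums rather than differences.

Let $q$ be a power of $3$. For $S\subseteq\F_q\cup\{\infty\}$, let $G_S$ be the graph on $\F_q^2$ in which two points are adjacent when the line through them has its slope in $S$. A partition of the $q+1$ slopes gives a partition of $K_{q^2}$ into such graphs.

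\begin{lemma}\label{lem:slopes}
Suppose that the vertices of a graph $J$ are distinct points of $\F_q^2$, and that its edges have distinct slopes, which form the set $S$. Then $G_S$ is $J$-decomposable. In particular, $G_S$ is $J$-decomposable for every $J$-tile $S\subseteq\F_q$.
\end{lemma}

\begin{proof}
Let $M\subseteq\F_q^*$ contain one element of each pair $\{\mu,-\mu\}$. Take the images of $J$ under all maps $P\mapsto\mu P+v$ with $\mu\in M$ and $v\in\F_q^2$. These maps preserve slopes. An edge $PQ$ of $G_S$ is parallel to exactly one edge $ab$ of $J$. For exactly one ordering of $P$ and $Q$ we have $Q-P=\mu(b-a)$ with $\mu\in M$, and then $\mu$ and $v=P-\mu a$ are determined. So $PQ$ lies in exactly one image.

Given a $J$-tile with labelling $\ell$, place the vertex $a$ at $(\ell(a),\ell(a)^2)$. The slope of the edge $ab$ is then $\ell(a)+\ell(b)$.
\end{proof}

\begin{lemma}\label{lem:onetile}
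Let $J$ be a graph on $j$ vertices with an edge $ab$, and let $\Gamma$ be a finite vector space over $\F_3$. Let $s\in\Gamma$ and $Z\subseteq\Gamma$ with $j^2|Z|+j^4\le|\Gamma|$. Then there is a $J$-tile in which $ab$ has sum $s$ and no other edge has its sum in $Z$.
\end{lemma}

\begin{proof}
Choose $\ell:V(J)\to\Gamma$ uniformly at random subject to $\ell(a)+\ell(b)=s$. Every $\F_3$-linear form in the labels that is not a multiple of $\ell(a)+\ell(b)$ is uniformly distributed on $\Gamma$. This applies to the sum of any other edge. It also applies to the difference of two labels and to the difference of two edge sums, since these forms are nonzero and their coefficients add up to $0$. So the probability that $\ell$ fails is less than $(j^2|Z|+j^4)/|\Gamma|\le1$.
\end{proof}

\subsection{Nearly perfect tilings}

Gruslys, Leader and Tan \cite{glt} showed that any finite subset of an integer lattice tiles a lattice of sufficiently high dimension. We need only a partial tiling, but in a very small dimension. The next lemma achieves this by laying tiles along sets of coordinates that hardly intersect. Such set systems are the designs of Nisan and Wigderson \cite{nw}, and the averaged condition used below is that of the weak designs of Raz, Reingold and Vadhan \cite{rrv}.

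\begin{lemma}\label{lem:nw}
Let $S\subseteq\F_3^m$ be non-empty. Then at least one sixth of $\F_3^{2m^2}$ can be covered by pairwise disjoint images of $S$ under injective affine maps.
\end{lemma}

\begin{proof}
Put $p=|S|/3^m$ and $L=\lceil1/(3p)\rceil$. Arrange the $2m^2$ coordinates in $m$ rows of length $2m$. For each $i\in[L]$, form a set $T_i$ by choosing one coordinate from each row, with all choices uniform and independent. For $i\ne l$,
\[
\mathbb E\,3^{|T_i\cap T_l|}=\Big(1+\frac1m\Big)^m<3.
\]
Let $B_i$ be the set of vectors whose restriction to $T_i$, read row by row, belongs to $S$. A {\em $T_l$-fibre} is a set of $3^m$ vectors obtained by fixing all coordinates outside $T_l$.

For each $l\in[L]$ and each $T_l$-fibre $\Phi$ that is disjoint from $B_1\cup\dots\cup B_{l-1}$, select the set $\Phi\cap B_l$. It is an injective affine image of $S$. Sets selected for the same $l$ lie in different fibres, and a set selected for $i<l$ lies in $B_i$. Hence the selected sets are pairwise disjoint.

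A $T_l$-fibre meets $B_i$ only if its fixed values on $T_i\setminus T_l$ agree with those of some element of $S$. So the proportion of $T_l$-fibres that meet $B_i$ is at most
\[
\frac{|S|}{3^{|T_i\setminus T_l|}}=p\,3^{|T_i\cap T_l|}.
\]
The expected proportion of vectors covered is therefore at least
\[
\sum_{l=1}^Lp\big(1-3p(l-1)\big)=Lp\Big(1-\frac{3p(L-1)}2\Big)\ge\frac13\cdot\frac12.
\]
Some choice of $T_1,\dots,T_L$ attains this value.
\end{proof}

\begin{lemma}\label{lem:near}
Let $0<\eps\le1/k$. There is an integer $D=O(\theta\log(1/\eps))$ with $3^D\ge1/\eps$ such that pairwise disjoint $H$-tiles cover all but at most $\eps3^D$ elements of $\F_3^D$.
\end{lemma}

\begin{proof}
Suppose that two partial tilings leave the sets $U\subseteq\Gamma$ and $U'\subseteq\Gamma'$ uncovered. Use the first on $\Gamma\times\{y\}$ for all $y\in\Gamma'$, and the second on $\{x\}\times\Gamma'$ for all $x\in U$. Then only $U\times U'$ is uncovered. Thus dimensions add while uncovered proportions multiply. In particular, $D$ may always be increased, so we can ignore the condition $3^D\ge1/\eps$. We treat the three terms in the definition of $\theta$.

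Let $q_0$ be the power of $3$ with $k\le q_0<3k$, and regard $V(H)$ as a subset of $\F_{q_0}$. The pair $(a+b,a^2+b^2)$ determines $\{a,b\}$. So $a\mapsto(a,a^2)$ gives an $H$-tile $S\subseteq\F_{q_0}^2\cong\F_3^m$, where $m=O(\log k)$. A product of $O(\log(1/\eps))$ copies of the partial tiling in Lemma~\ref{lem:nw} gives $D=O(\log^2k\,\log(1/\eps))$.

The tile $S$ alone covers a proportion $p\ge e(H)/(9k^2)$ of $\F_3^m$. A product of $\lceil p^{-1}\log(1/\eps)\rceil$ copies of this partial tiling gives the second bound.

For the third bound, we use cyclotomic classes as in \cite{w72,bp}. Let $d$ be the degeneracy of $H$. Let $s$ be least with $N=3^s-1\ge2k^2/\eps$, and put $D=(2d+2)s$ and $q=3^D$. Then $D=O(d\log(1/\eps))$, $N\mid q-1$, and
\[
q/N^d-d\sqrt q\ge(N-d)\sqrt q>k.
\]
Let $C_0$ be the subgroup of index $N$ in $\F_q^*$, and assign distinct cosets of $C_0$ to the edges of $H$. Label the vertices one by one, so that each has at most $d$ neighbours labelled earlier. By Theorem~\ref{thm:weil}, we can keep the labels distinct and put the sum of each edge in its assigned coset. The multiples of the resulting tile by the elements of $C_0$ partition the union of these $e(H)$ cosets. Do this for $\lfloor N/e(H)\rfloor$ disjoint sets of cosets. At most $1+e(H)q/N\le\eps q$ elements remain.
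\end{proof}

\subsection{The exact decomposition}

To finish the tiling, we prepare tiles of a second graph $J$, each of which can give up one element. These elements are placed so that they can complete any uncovered slope to an $H$-tile.

\begin{theorem}\label{thm:one}
Let $J$ be a graph on $j\ge k$ vertices, and let $e_0$ be an edge of $J$. There is an integer $u$ with $4j\le u\le j^{O(\theta)}$ such that $K_u$ decomposes into copies of $H$, $J-e_0$ and $J$, with at least one copy of $J$.
\end{theorem}

\begin{proof}
Let $m$ be least with $3^m\ge2j^4$, and put $\Gamma_1=\F_3^{2m}$. Let $R$ be the union of two complementary $m$-dimensional subspaces of $\Gamma_1$. Then $0\in R$, $R+R=\Gamma_1$ and $|R|<2\cdot3^m$. For each $\rho\in R$ in turn, choose a $J$-tile $S_\rho\subseteq\Gamma_1$ in which $e_0$ has sum $\rho$, and whose other sums avoid $R$ and the earlier tiles. The set to be avoided has at most $j^23^m$ elements, and $j^43^m+j^4\le9^m$, so Lemma~\ref{lem:onetile} applies. The tiles $S_\rho$ are pairwise disjoint.

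Let $\Gamma_2=\F_3^D$ and a family $\mathcal T$ of disjoint $H$-tiles in $\Gamma_2$ be given by Lemma~\ref{lem:near} with $\eps=1/(4j^89^m)$. Identify $\Gamma_1\times\Gamma_2$ with the additive group of $\F_q$, where $q=3^{2m+D}$, and put $u=q^2$. Then $4j\le u\le j^{O(\theta)}$. We start with the following disjoint tiles in $\F_q$:
\begin{itemize}
\item[(1)] the $J$-tiles $S_\rho\times\{y\}$, for $\rho\in R$ and $y\in\Gamma_2$;
\item[(2)] the $H$-tiles $\{x\}\times T$, for $x\in\Gamma_1\setminus\bigcup_\rho S_\rho$ and $T\in\mathcal T$.
\end{itemize}
They miss at most $\eps q$ elements.

Next we deal with the slope $\infty$. Draw $H$ in $\F_q^2$ with distinct slopes as in Lemma~\ref{lem:slopes}, and apply an invertible linear map that makes one edge vertical. The new slopes form a set $Z_0\cup\{\infty\}$ with $|Z_0|<k^2$, and $G_{Z_0\cup\{\infty\}}$ is $H$-decomposable. Discard every tile that meets $Z_0$. Let $\Lambda\supseteq Z_0$ be the set of elements of $\F_q$ that lie in no remaining tile. Since $|\Gamma_2|\ge1/\eps\ge4j^8$,
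\[
|\Lambda|\le\eps9^m|\Gamma_2|+j^4\le\frac{|\Gamma_2|}{2j^4}.
\]

We now put the elements $(x,y)$ of $\Lambda\setminus Z_0$ into new $H$-tiles, one at a time. Let $Z\subseteq\Gamma_2$ be the set of second coordinates that occur in $\Lambda$ or in the new tiles built so far. At every stage,
\[
|Z|\le j^2|\Lambda|\le\frac{|\Gamma_2|}{2j^2}.
\]
Fix an edge $ab$ of $H$. Lemma~\ref{lem:onetile} gives a labelling $\ell_2$ of an $H$-tile in $\Gamma_2$ in which $ab$ has sum $y$ and the other sums avoid $Z$. Write $x=\rho_1+\rho_2$ with $\rho_1,\rho_2\in R$. Put $\ell_1(a)=\rho_1$, $\ell_1(b)=\rho_2$, and $\ell_1=0$ on the other vertices. The labelling $(\ell_1,\ell_2)$ defines an $H$-tile that contains $(x,y)$.

Every other element of this tile has the form $(\rho,y')$ with $\rho\in\{0,\rho_1,\rho_2\}\subseteq R$ and $y'\notin Z$. So it is the sum of $e_0$ in the tile $S_\rho\times\{y'\}$, which has been neither discarded nor changed. We take the element away from that tile, leaving a $(J-e_0)$-tile.

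At the end, $\F_q\setminus Z_0$ is partitioned into $H$-tiles, $(J-e_0)$-tiles and $J$-tiles. Some $J$-tile survives because $Z\ne\Gamma_2$. The theorem follows from Lemma~\ref{lem:slopes}.
\end{proof}

\section{Decompositions of dense graphs}

As in \cite{bklo}, it helps to work with a regular graph built from $H$. With $q_0$ as in the proof of Lemma~\ref{lem:near}, place the vertices of $H$ at distinct points $(a,a^2)$ of $\F_{q_0}^2$. The difference of two distinct such points determines their ordered pair. Hence the translates of this copy of $H$ are edge-disjoint. Their union $F$ is an $H$-decomposable $r$-regular graph on $f$ vertices, where
\[
r=2e(H),\qquad 9\le k^2\le f=q_0^2<9k^2,\qquad e(F)=f\,e(H).
\]
Each vertex of $F$ plays the part of each vertex of $H$ in exactly one translate. We also fix
\[
g=rf^{c_0}=k^{O(1)}.
\]
Since $rf\mid g$, the blow-up $G[g]$ of any graph $G$ is $F$-divisible.

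\subsection{Absorbers}

\begin{lemma}\label{lem:switch}
Let $z_1,z_2,z_3,z_4$ be distinct vertices. There is a graph $W$ on these and at most $2f^2$ new vertices, with no edge $z_iz_l$, such that $W+\{z_1z_2,z_3z_4\}$ and $W+\{z_2z_3,z_4z_1\}$ are $F$-decomposable. In both decompositions, each copy of $F$ meets $\{z_1,z_2,z_3,z_4\}$ in one vertex or in the two ends of an added edge.
\end{lemma}

\begin{proof}
Take an $r\times r$ array of new vertices with the cell $(1,1)$ left empty. Join $z_1$ and $z_3$ to all vertices of the array. Add $z_2$ to the first row and $z_4$ to the first column, so that every row and every column is an $r$-set. Fix a vertex $x$ of $F$. Using further new vertices, extend each row and each column to a copy of $F-x$ in which it plays the neighbourhood of $x$. Two of these copies share at most one vertex. This defines $W$.

For the first decomposition, complete the rows to copies of $F$ with $z_1$, and the columns with $z_3$. For the second, exchange $z_1$ and $z_3$.
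\end{proof}

\begin{lemma}\label{lem:absorber}
Let $X$ be an $r$-regular graph with $f\mid v(X)$, and call its vertices roots. There are graphs $A\subseteq A^*$ on a common vertex set, in which the roots form an independent set, such that
\begin{itemize}
\item[$(1)$] $A^*$ has at most $4f^4v(X)$ vertices and maximum degree at most $5f^3$;
\item[$(2)$] $A$ and $A+X$ have $F$-decompositions in which the vertex set of every copy is a clique of $A^*+X$;
\item[$(3)$] two roots with a common neighbour in $A^*$ are adjacent in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition the roots into $f$-sets. Make each $f$-set the first column of an $f\times f$ array whose other entries are new vertices. Let $Y$ consist of a copy of $F$ on each row, and let $Y'$ consist of a copy of $F$ on each column that is not a first column. Colour $X+Y'$ red and $Y$ blue. These are edge-disjoint $r$-regular graphs on the same vertex set. Pairing the red edges with the blue edges at each vertex splits them into closed trails whose colours alternate.

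Consider such a trail $x_1x_2\cdots x_{2s}$, where $s\ge2$ and $x_1x_2$ is red. Draw it clockwise as a polygon, drawing a repeated vertex once for each visit. Inside the polygon, add a cycle $y_1y_2\cdots y_{2s}$ on new vertices, the edges $x_iy_i$ for $i\in[2s]$, and the edges $y_iy_{2s+1-i}$ for $2\le i\le s-1$. The drawing is bipartite, and its $3s-1$ bounded faces are $4$-cycles. Colour its vertices black and white properly, with $x_1$ black. On the corners of each bounded face, attach a graph $W$ from Lemma~\ref{lem:switch}. Let $A_0$ be the union, over all trails, of the interior edges and the attached graphs.

Traverse every bounded face clockwise, and give its graph $W$ the two sides that run from black to white. An interior edge is traversed once in each direction, so it is given away exactly once. The boundary edges given away are exactly the red ones. Hence $A_0+X+Y'$ is $F$-decomposable. Using the sides that run from white to black instead shows that $A_0+Y$ is $F$-decomposable. Put $A=A_0+Y+Y'$. Then
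\[
A=(A_0+Y)+Y'\qquad\text{and}\qquad A+X=(A_0+X+Y')+Y
\]
are both $F$-decomposable.

Join two vertices in $A^*$ if they lie in a common copy of $F$ in one of these two decompositions and are not both roots. By Lemma~\ref{lem:switch}, two roots in a common copy are consecutive on a trail, and so are adjacent in $X$. This gives (2).

A non-root entry of an $f\times f$ array is adjacent in $A^*$ to no root except the one in its row. A vertex $y_i$ is adjacent to no root except possibly $x_i$. The roots adjacent to a new vertex of a graph $W$ are corners of its face; there are at most two of them, and two such roots are consecutive on a trail. This gives (3).

The trails have total length $rf\,v(X)\le f^2v(X)$. So
\[
v(A^*)\le\Big(f+f^2+\frac32f^2\cdot2f^2\Big)v(X)\le4f^4v(X).
\]
Each vertex belongs to at most $2f$ of the graphs $W$, so its degree in $A^*$ is at most $2f(2f^2+4)+2f\le5f^3$.
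\end{proof}

We use Lemma~\ref{lem:absorber} in the following way. Let $X$ be an $F$-divisible graph on $U_0\times[g]$ with no edge inside a class. Split each vertex $x$ into $d_X(x)/r$ vertices of degree $r$. The resulting graph $\widetilde X$ has $2e(X)/r$ vertices, which is a multiple of $f$. Let $A\subseteq A^*$ be given by Lemma~\ref{lem:absorber} for $\widetilde X$. Let $\phi$ send each root to the element of $U_0$ that indexes the class it came from. We call $(A,A^*,\phi)$ an {\em absorber} for $X$. Roots that are adjacent in $\widetilde X$ have different images under $\phi$, and hence so do roots with a common neighbour in $A^*$.

\begin{lemma}\label{lem:lift}
Let $(A,A^*,\phi)$ be an absorber for $X$. Suppose that $\phi$ is extended to a map from $V(A^*)$ to a set $U\supseteq U_0$, so that the edges of $A^*$ are sent to distinct $2$-subsets of $U$, none of which is the projection of an edge of $X$. Then $\phi(A)$ and $X+\phi(A)[g]$ are $F$-decomposable.
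\end{lemma}

\begin{proof}
Let $\psi$ send each root to the vertex of $X$ it came from, and each other vertex $z$ to $(\phi(z),1)$. Both $\phi$ and $\psi$ are injective on every clique of $A^*+\widetilde X$. Moreover, $\phi$ is injective on the edges of $A$, and $\psi$ is injective on the edges of $A+\widetilde X$. By Lemma~\ref{lem:absorber}(2), the graphs $\phi(A)$ and $X+\psi(A)$ are $F$-decomposable.

The graph $\phi(A)[g]-\psi(A)$ is the edge-disjoint union of the graphs $\phi(Q)[g]-\psi(Q)$, where $Q$ runs over the copies of $F$ in the decomposition of $A$. Each of them is $F$-decomposable by the remark after Theorem~\ref{thm:td}.
\end{proof}

\subsection{Blow-ups of dense graphs}

Call a graph $G$ {\em good} if $G[g]$ is $H$-decomposable. An edge-disjoint union of good graphs is good. By Theorem~\ref{thm:td}, $H$ is good, and hence so is every $H$-decomposable graph. Let $K_u^-$ denote $K_u$ with one edge deleted.

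\begin{lemma}\label{lem:ku}
There is an integer $u$ with $4f\le u\le k^{O(\theta)}$ such that $K_u$ and $K_u^-$ are both good.
\end{lemma}

\begin{proof}
Let $e_0$ be a single edge on $U_0=\{1,2\}$, and let $X$ be its blow-up, which is $F$-divisible. Take an absorber $(A,A^*,\phi)$ for $X$. Extend $\phi$ by sending the non-root vertices to distinct new elements. Since roots with a common neighbour have different images, Lemma~\ref{lem:lift} applies. Put $J=\phi(A)+e_0$. Then $J-e_0$ and $J[g]$ are $F$-decomposable, so $J-e_0$ and $J$ are good. Also $f\le v(J)\le k^{O(1)}$.

Theorem~\ref{thm:one} now decomposes $K_u$ into good graphs, one of which is a copy of $J$. Deleting $e_0$ from that copy gives a decomposition of $K_u^-$ into good graphs.
\end{proof}

\begin{lemma}\label{lem:good}
Let $u$ be as in Lemma~\ref{lem:ku}, and put $\beta=u^{-c_0-50}$. Then every $\beta$-dense graph is good.
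\end{lemma}

\begin{proof}
Let $G$ be $\beta$-dense with $n$ vertices, so that $n\ge u^{c_0+50}$. Put $s=\lceil n/u^{10}\rceil$. Split a set of $u^{10}s$ points into $u$ equal parts, split each part in the same way, and continue for ten rounds. Applying Theorem~\ref{thm:td} to every splitting gives edge-disjoint blocks of size $u$ that cover all pairs except those inside the final parts, which have size $s$. Delete $u^{10}s-n<u^{10}$ points and all blocks through them. Each of the $n$ remaining points has at most $s+u^{11}\le2u^{-10}n$ non-neighbours in the union of the remaining blocks.

Identify these points with $V(G)$ by a uniformly random bijection. Call a block {\em broken} if it is not a clique of $G$. Fix $x\in V(G)$ and condition on its point. At most $\beta n$ blocks through $x$ contain a non-edge at $x$. The blocks through $x$ contain at most $un/2$ other pairs, each of which is a non-edge with probability at most $2\beta$. So the expected number of broken blocks through $x$ is at most $2\beta un\le u^{-11}n$.

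Exchanging two vertices other than $x$ changes this number by at most $2$. Hence, exposing the bijection one point at a time gives a martingale with differences at most $2$. By Azuma's inequality, more than $2u^{-11}n$ blocks through $x$ are broken with probability at most $\exp(-u^{-22}n/8)<1/n$. Fix a bijection for which this happens for no $x$.

Let $G'\subseteq G$ be the union of the unbroken blocks. It is $u^{-9}$-dense, and $fu^{-9}\le u^{-8}\le(4fu)^{-4}$. Apply Corollary~\ref{cor:cover} to $G'$ with $L=G-G'$. Each block loses at most one edge. Thus $G$ decomposes into copies of $F$, $K_u$ and $K_u^-$, all of which are good.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $H$ be a graph with $k\ge3$ vertices, none of them isolated. Then every $H$-divisible graph $G$ with
\[
\delta(G)\ge\big(1-k^{-c\,\theta(H)}\big)v(G)
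\]
is $H$-decomposable. In particular, for $n\ge k^{c\,\theta(H)}$, the graph $K_n$ is $H$-decomposable if and only if $e(H)\mid\binom n2$ and $\gcd(H)\mid n-1$.
\end{theorem}

\begin{proof}
We start with $\gamma=k^{-c\theta}$. Each of Steps 1--3 removes an $H$-decomposable subgraph, and turns a $\gamma$-dense graph into a $k^{O(1)}\sqrt\gamma$-dense graph. We keep the letters $G$ and $\gamma$ for the current graph and its parameter. If $c$ is large enough, then $\gamma$ stays below any prescribed bound of the form $k^{-O(\theta)}$. Lemma~\ref{lem:greedy} and Corollary~\ref{cor:cover} are always applied with single edges as blocks, with $\Delta=k^{O(1)}$, and with $k^{O(1)}\gamma$ in place of $\gamma$. Recall that $\gamma v(G)\ge1$.

\medskip\noindent{\em Step 1: making $G$ $F$-divisible.}
Greedily remove fewer than $f$ copies of $H$, so that $e(F)=f\,e(H)$ divides $e(G)$. The graph remains $H$-divisible.

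For $a\in V(H)$, define a graph $F_a$ as follows. Take a vertex of $F$ and the translate of $H$ in which it plays $a$. Split this vertex into a first root, which keeps the edges of that translate, and a second root, which keeps its other edges. Then $F_a$ is $H$-decomposable and has $e(F)$ edges. Its roots have degrees $d_H(a)$ and $r-d_H(a)$, and its other vertices have degree $r$.

List the vertices of $G$ as $x_1,\dots,x_n$, and put $\sigma_i=\sum_{l\le i}d_G(x_l)$. Since $\gcd(H)\mid\sigma_i$, there is a list of fewer than $r$ vertices of $H$, with repetitions allowed, whose degrees add up to $\sigma_i$ modulo $r$. For each $i<n$ and each $a$ in this list, we seek a copy of $F_a$ with first root $x_i$ and second root $x_{i+1}$. Lemma~\ref{lem:greedy}, applied to a disjoint union of copies of $K_{f+1}^-$, provides these copies edge-disjointly. Remove them. Since $\sigma_0=0$ and $\sigma_n=2e(G)\equiv0\pmod r$, each $x_i$ loses $\sigma_i-\sigma_{i-1}=d_G(x_i)$ edges modulo $r$. So $G$ is now $F$-divisible. Steps 2 and 3 remove only copies of $F$, and so preserve this property.

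\medskip\noindent{\em Step 2: forming independent classes.}
Partition $V(G)$ into classes of size $g$ and a set $V_0$ with $|V_0|<g$. Let $L$ consist of the edges inside a class or inside $V_0$. Apply Corollary~\ref{cor:cover} to $G-L$ and $L$, and remove the resulting copies of $F$. Now $V_0$ and all the classes are independent sets.

\medskip\noindent{\em Step 3: removing $V_0$.}
For each $x\in V_0$ in turn, use Theorem~\ref{thm:hs} to partition the neighbourhood of $x$ into $r$-cliques that are edge-disjoint from those chosen earlier. This is possible because $r\mid d_G(x)$, and the earlier cliques use fewer than $gr$ edges at each vertex. Let $G'$ be obtained from $G$ by deleting $V_0$ and the edges of all these cliques.

Apply Lemma~\ref{lem:greedy} to $G'$, with $r$ separate roots for each clique, to extend every clique to a clique of order $f-1$. The extensions are edge-disjoint. Each extended clique, together with its vertex $x$, contains a copy of $F$ in which the neighbours of $x$ form the original $r$-clique. Remove these copies, and then delete the vertices of $V_0$, which have become isolated.

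\medskip\noindent{\em Step 4: absorbing.}
Now $G$ is an $F$-divisible $\gamma$-dense graph on a set $U\times[g]$, with independent classes. Let $G_0$ be the graph on $U$ in which two elements are adjacent when $G$ contains all $g^2$ edges between their classes. Then $G_0$ is $g^2\gamma$-dense. The graph $X=G-G_0[g]$ is $F$-divisible, and each class meets at most $g^4\gamma|U|$ of its edges.

Take an absorber $(A,A^*,\phi)$ for $X$. Each element of $U$ is the image of at most $g^4\gamma|U|$ roots, and $v(A^*)\le4f^4g^4\gamma|U|^2$. By Lemma~\ref{lem:greedy}, we can extend $\phi$ so that the edges of $A^*$ go to distinct edges of $G_0$, and so that $G_0-\phi(A)$ is $k^{O(1)}\sqrt\gamma$-dense. For large $c$, this graph is $\beta$-dense. Finally,
\[
G=\big(X+\phi(A)[g]\big)+\big(G_0-\phi(A)\big)[g].
\]
The first term is $H$-decomposable by Lemma~\ref{lem:lift}, and the second by Lemma~\ref{lem:good}.
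\end{proof}

Caro and Yuster \cite{cy} determined $P(H,K_n)$ for fixed $H$ and large $n$. Combining their argument with Theorem~\ref{thm:main} gives a quasi-polynomial range for their formula.

\begin{corollary}\label{cor:packing}
Let $H$ and $c$ be as in Theorem~\ref{thm:main}, let $h=\gcd(H)$, and let $n\ge2k^{c\,\theta(H)+1}$. Define integers $M$ and $b$ by
\[
n\Big\lfloor\frac{n-1}{h}\Big\rfloor=M\cdot\frac{2e(H)}h+b,\qquad 0\le b<\frac{2e(H)}h.
\]
If $h\mid n-1$ and $1\le b\le h$, then $P(H,K_n)=M-1$. In all other cases, $P(H,K_n)=M$.
\end{corollary}

\begin{proof}
Let $a$ be the remainder of $n-1$ modulo $h$. The edges missed by a packing form a graph whose degrees are all congruent to $a$ modulo $h$. Hence $P(H,K_n)\le M$. For a packing of size $M$, this graph has degree sum $n(n-1)-2Me(H)=na+bh$, which is even.

If $a>0$, let $L$ have $b$ vertices of degree $a+h$ and $n-b$ vertices of degree $a$. Such a graph exists by the Erd\H os--Gallai criterion \cite{eg}, because these degrees lie between $1$ and $2k-2$, and $n\ge k^2$. If $a=0$ and either $b=0$ or $b>h$, let $L$ be $h$-regular on $b$ vertices. If $a=0$ and $1\le b\le h$, no simple graph has degree sum $bh$ and all degrees divisible by $h$, so $P(H,K_n)\le M-1$. In this case, let $L$ be $h$-regular on $b+2e(H)/h>h$ vertices.

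In each case $K_n-L$ is $H$-divisible and $(2k/n)$-dense. Theorem~\ref{thm:main} gives a packing of the required size.
\end{proof}

\section{Optimal $(n,t,w,w-2)$-CPECC and LPECC codes}

We need the following bounds of Liu et al.

\begin{theorem}[{\cite[Theorems 3.11, 4.2 and 4.3]{ltz}}]\label{thm:ltz}
Let $w\ge3$, $t\ge1$ and $n\ge(2w-3)(t+1)$. Then
\[
C'(n,t,w,w-2)\le\frac{n(n-1)}{2(2w-3)(t+1)}
\]
and
\[
C'(n+1,t,w,w-2)\le C(n,t,w,w-2)\le\frac{n(n+1)}{2(2w-3)(t+1)}.
\]
\end{theorem}

The formulas in the next theorem, and the graph used in its proof, are from \cite[Theorem 3.16 and Corollary 4.5]{ltz}, where $t$ and $w$ are fixed and no bound on $n$ is given. What is new is the range of $n$. It is quasi-polynomial in $t$ uniformly in $w$, and polynomial in $t$ when $w$ is fixed.

\begin{theorem}\label{thm:codes}
There is an absolute constant $c'$ with the following property. Let $w\ge3$ and $t+1=(w-1)x+(w-2)y$, where $x$ and $y$ are positive integers; such $x,y$ exist whenever $t\ge(w-1)(w-2)$. If $n\ge t^{c'\min\{w,\,\log^2t\}}$, then
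\[
C'(n,t,w,w-2)=\Big\lfloor\frac{n(n-1)}{2(2w-3)(t+1)}\Big\rfloor,\qquad
C(n,t,w,w-2)=\Big\lfloor\frac{n(n+1)}{2(2w-3)(t+1)}\Big\rfloor.
\]
\end{theorem}

\begin{proof}
Let $H$ have $x$ components $K_{2w-2}$ and $y$ components $K_{2w-3}$. Then $\gcd(H)=1$, $e(H)=(2w-3)(t+1)$ and $v(H)\le3(t+1)\le t^4$. The degeneracy of $H$ is $2w-3$, so $\theta(H)=O(\min\{w,\log^2t\})$. By Corollary~\ref{cor:packing}, $K_n$ contains $M=\lfloor\binom n2/e(H)\rfloor$ edge-disjoint copies of $H$.

Let $\mathcal P_i$ be the family of $w$-cliques of the $i$th copy. A set meeting all of them has at least $(w-1)x+(w-2)y=t+1$ elements, which gives Property $\mathbf A(t)$. Cliques from different copies share at most one point, which gives Property $\mathbf C(w-2)$. So $C'(n,t,w,w-2)\ge M$. Apply this to $n$ and $n+1$, and use Theorem~\ref{thm:ltz}.
\end{proof}

\section{Concluding remarks}

We have shown that Wilson's theorem, its extension to dense host graphs, and the exact formula for packing numbers all hold from a quasi-polynomial order onwards, for every graph $H$. We do not know whether $n_0(H)\le k^{O(1)}$ always holds, and we have no superpolynomial lower bound. The only superpolynomial loss in the proof is in Lemma~\ref{lem:near}: a bound $D=O(\log(1/\eps))$ there would give a polynomial bound in Theorem~\ref{thm:main}. It would also be interesting to prove Theorem~\ref{thm:main} for arbitrary uniform hypergraphs, which are the objects needed for cooling codes with $e<w-2$.

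\end{document}
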